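\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\dd{\,{\rm d}}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\de{\partial}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\SS{\mathbb{S}}
\def\Re{{\rm Re}}
\def\sfr{\mathsf{r}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\step}[1]{\medskip\noindent$\diamond$ \textbf{#1}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
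\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Cooling in the inelastic Boltzmann equation]{Haff's law and the instability of homogeneous cooling in the inelastic Boltzmann equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe how the long-time behavior of the Boltzmann equation for inelastic hard spheres on $\TT^3$ depends on the Knudsen number $1/\nu$, for an arbitrary restitution coefficient. For $\nu\ll1$, we prove that large initial data, which may contain vacuum and need not be regular in velocity, give global solutions. These become spatially homogeneous and cool according to \emph{Haff's law}: the temperature is comparable to $(1+\nu t)^{-2}$. For $\nu\gg1$, we prove that homogeneous cooling states are \emph{nonlinearly unstable} under spatially inhomogeneous perturbations. Both results use a frequency-dependent hypocoercive functional that quantifies phase mixing. Neither requires an entropy, nor the stability of the spatially homogeneous dynamics.
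\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider a granular gas which cools freely in a periodic box. Its distribution function $F=F(t,x,v)\geq0$ solves the Boltzmann equation for inelastic hard spheres
\begin{equation}\label{eq:Bolt}
\de_tF+v\cdot\nabla_xF=\nu Q(F,F),\qquad t\geq0,\quad x\in\TT^3=(\RR/2\pi\ZZ)^3,\quad v\in\RR^3.
\end{equation}
The inverse Knudsen number $\nu>0$ is proportional to the size of the box measured in mean free paths. The collision operator is
\[
Q(f,g)=Q^+(f,g)-fLg,\qquad Lg(v)=\int_{\RR^3}|v-w|g(w)\dd w,
\]
where the gain term is defined by duality:
\begin{equation}\label{def:Q}
\int_{\RR^3} Q^+(f,g)\varphi\dd v=\frac1{4\pi}\iint_{\RR^6}\int_{\SS^2}f(v)g(w)|v-w|\varphi(v')\dd\sigma\dd v\dd w .
\end{equation}
Given the \emph{restitution coefficient} $\sfr\in[0,1)$, the velocities after a collision are
\[
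v'=v-\frac\beta2(u-|u|\sigma),\qquad w'=w+\frac\beta2(u-|u|\sigma),\qquad u=v-w,\quad\beta=\frac{1+\sfr}2 .
\]
Momentum is conserved and energy is lost:
\begin{equation}\label{eq:cons}
v'+w'=v+w,\qquad |v'|^2+|w'|^2=|v|^2+|w|^2-\frac{1-\sfr^2}{4}\big(|u|^2-|u|\,u\cdot\sigma\big).
\end{equation}
We give $\TT^3$ unit measure and write $\bar F=\int F\dd x$. After rescaling $\nu$ and a Galilean transformation, we may assume that
\begin{equation}\label{eq:normal}
\int_{\RR^3}\bar F\dd v=1,\qquad\int_{\RR^3} v\bar F\dd v=0 .
\end{equation}

Because of \eqref{eq:cons}, there is no Maxwellian equilibrium and no $H$-theorem. Haff \cite{Haff} predicted that the temperature decays like $(1+\nu t)^{-2}$. For spatially homogeneous solutions this was proved by Mischler and Mouhot \cite{MM06}; see also \cite{BGP,AL10}. They also constructed \emph{homogeneous cooling states} $(1+\nu t)^3G((1+\nu t)v)$, for which
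\begin{equation}\label{eq:profile}
\nabla_v\cdot(vG)=Q(G,G).
\end{equation}
Uniqueness and stability of $G$ within the homogeneous equation are known for $\sfr$ close to $1$ \cite{MM09}. To our knowledge they are open for general $\sfr$.

Once dependence on $x$ is allowed, the physics literature describes two different behaviors \cite{GZ,McN,BDKS}. In a small box the gas stays homogeneous and obeys Haff's law. In a large box homogeneous cooling is unstable, and the gas develops shear flows and clusters. This picture is based on simulations and on hydrodynamic approximations. Justifying it from \eqref{eq:Bolt} is an old problem, and even global existence is open in general, since the DiPerna--Lions theory needs an entropy bound; see the surveys \cite{Vil06,CHMR}.

The available results cover a one-dimensional model \cite{BP}, gases that disperse to vacuum in the whole space \cite{Alonso}, and nearly elastic gases. In the last class, Tristani \cite{Tristani} treated weakly inhomogeneous solutions with a thermal bath, in the spirit of the elastic result \cite{AEP}. The work closest to ours is that of Alonso, Lods and Tristani \cite{ALT}. They obtained global solutions and a local form of Haff's law for small perturbations of the cooling state, in a hydrodynamic regime where $1-\sfr$ is small in terms of the Knudsen number. These results on the torus perturb the spectral gap of the elastic operator, which is not available for general $\sfr$.

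The regime $\nu\ll1$ was studied by Bedrossian, Coti Zelati and Dolce \cite{BCZD} for the elastic non-cutoff equation near a Maxwellian. For spatial frequencies $|k|\gg\nu$, they use a hypocoercive energy \cite{Vil09} containing the mixed inner product
\begin{equation}\label{eq:BCZD}
b_{\nu,k}\,\Re\jap{ik f_k,\nabla_v f_k}_{L^2_v},\qquad b_{\nu,k}\approx(\nu/|k|)^{\frac1{1+2s}}|k|^{-1},
\end{equation}
where $s$ is the order of the angular singularity. The dissipation that transport produces through \eqref{eq:BCZD} is so strong that the compact part of the linearized collision operator can be treated as an error. For hard spheres, velocity averaging, which we prove with an $s=0$ analogue of \eqref{eq:BCZD}, plays a similar role and applies to the nonlinear terms as well. It therefore needs no information on the spectrum of the collision operator, which makes it suitable for \eqref{eq:Bolt}.

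We regard distribution functions as functions of $v$ with values in $\cH=H^2(\TT^3)$, normed by $|\phi|_\cH^2=\sum_k(1+|k|^2)^2|\phi_k|^2$. For $\alpha\geq0$ we set
\[
\norm{f}_{p,\alpha}=\big\lVert\e^{\alpha|v|}|f|_\cH\big\rVert_{L^p_v},\qquad\norm f_\alpha=\norm f_{1,\alpha}+\norm f_{2,\alpha},\qquad X_\alpha=\{f:\norm f_\alpha<\infty\}.
\]
By a \emph{solution} we mean a distributional solution which, on each compact time interval, is continuous with values in $X_\alpha$ for some $\alpha>0$. The first theorem concerns small boxes.

\begin{theorem}\label{thm:main}
Let $\sfr\in[0,1)$ and $a_0,K>0$. There exist $\nu_0,\kappa,a_1,C>0$, depending only on $\sfr,a_0,K$, with the following property. If $0<\nu\leq\nu_0$ and $F_{in}\geq0$ satisfies \eqref{eq:normal} and $\norm{F_{in}}_{a_0}\leq K$, then \eqref{eq:Bolt} has a unique global solution $F$ with datum $F_{in}$. It is nonnegative, and for all $t\geq0$ the following hold.

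\smallskip\noindent{\rm(i)} The energy obeys Haff's law:
\[
\frac{C^{-1}}{(1+\nu t)^2}\leq\iint|v|^2F(t,x,v)\dd x\dd v\leq\frac{C}{(1+\nu t)^2}.
\]

\noindent{\rm(ii)} The solution becomes homogeneous: $\norm{\bar F(t)}_{1,a_1(1+\nu t)}\leq C$ and
\[
\norm{F(t)-\bar F(t)}_{1,a_1(1+\nu t)}\leq C(1+\nu t)^{-\kappa}\norm{F_{in}-\bar F_{in}}_{a_0}.
\]

\noindent{\rm(iii)} The macroscopic fields $(\rho,\mathsf m,\mathsf e)=\int(1,v,|v|^2)F\dd v$ satisfy
\[
\norm{\rho-1}_{L^\infty_x}+(1+\nu t)\norm{\mathsf m}_{L^\infty_x}+(1+\nu t)^2\norm{\mathsf e-\bar{\mathsf e}}_{L^\infty_x}\leq C(1+\nu t)^{-\kappa}.
\]
\end{theorem}

\begin{remark}
The datum need not be close to a homogeneous state, and $\rho(0,\cdot)$ may vanish on an open set. The case $\sfr=0$ is included. By (i) and (iii), once $\nu t$ is large, the local temperature $(\mathsf e/\rho-|\mathsf m|^2/\rho^2)/3$ is comparable to $(1+\nu t)^{-2}$ at every point $x$.
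\end{remark}

The second theorem shows that (ii) fails in large boxes. We call \emph{cooling profile} a continuous solution $G$ of \eqref{eq:profile} which satisfies \eqref{eq:normal} and $0<G(v)\leq A\e^{-b|v|}$ for some $A,b>0$. By \cite[Theorem 1.1]{MM06}, a cooling profile exists for every $\sfr\in(0,1)$.

\begin{theorem}\label{thm:inst}
Let $G$ be a cooling profile. There exists $\nu_1$ such that, for every $\nu\geq\nu_1$, one can find $\delta_0>0$, a function $\varphi\in C_c^\infty(\TT^3\times\RR^3)$ with $\bar\varphi=0$, and positive sequences $\eps_n\to0$ and $t_n$ with the following property. The datum $G+\eps_n\varphi$ is nonnegative, the corresponding solution $F^n$ of \eqref{eq:Bolt} exists on $[0,t_n]$, and
\[
\norm{F^n(t_n)-\bar F^n(t_n)}_{L^1(\TT^3\times\RR^3)}\geq\delta_0 .
\]
\end{theorem}

\begin{remark}
The thresholds $\nu_0$ and $\nu_1$ are obtained by compactness, and we do not prove that there is a single critical value. Theorem \ref{thm:main} does not assert that $\bar F$ converges to a cooling state, which is a question about the homogeneous equation. Theorem \ref{thm:inst} proves the growth of inhomogeneities, but does not describe the later formation of clusters.
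\end{remark}

\section{Outline of the proof}\label{sec:outline}

\subsection{The two regimes}
We use the self-similar variables of \cite{MM06},
\begin{equation}\label{def:g}
F(t,x,v)=\e^{3\tau}g(\tau,x,\e^\tau v),\qquad\tau=\log(1+\nu t).
\end{equation}
They turn \eqref{eq:Bolt} into the autonomous equation
\begin{equation}\label{eq:g}
\de_\tau g+\cT g=Q(g,g),\qquad\cT g=\nabla_v\cdot(vg)+\nu^{-1}v\cdot\nabla_xg .
\end{equation}
Cooling slows transport and collisions by the same factor. Hence the behavior of the frequency $k\in\ZZ^3$ is governed, at all times, by the ratio $|k|/\nu$.

\step{Mixing regime: $|k|\gg\nu$.}
Hard spheres have no diffusion in $v$, so we use velocity averaging. We prove it with the following analogue of \eqref{eq:BCZD}, which has one derivative fewer and $s=0$ in the coefficient:
\begin{equation}\label{def:M}
\cM_k=\frac{\nu}{|k|^2}\Re\big\langle ikf_k,\nabla_v\jap{\nabla_v}^{-1}f_k\big\rangle_{L^2_v},\qquad k\neq0 .
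\end{equation}
The associated dissipation is the norm of $H^{-3/2}(\RR^3_v;\cH)$, denoted by $\norm\cdot_*$.

\begin{proposition}\label{prop:mix}
Let $T\leq1$ and let $f\in C([0,T];L^2(\RR^3;\cH))$ solve $\de_\tau f+\cT f=s$. For $k_0\geq1$, let $f_{\geq k_0}$ be the sum of the Fourier modes of $f$ with $|k|\geq k_0$. Then, for an absolute constant $C$,
\[
\int_0^T\norm{f_{\geq k_0}}_*^2\dd\tau\leq\frac{C\nu}{k_0}\Big(\sup_{[0,T]}\norm f_{2,0}^2+\int_0^T\norm s_{2,0}^2\dd\tau\Big).
\]
\end{proposition}

This is a form of the velocity averaging lemma \cite{GLPS}, and related commutator proofs appear in \cite{ArLe,JLT}. Write $g=\bar g+h$. When $\nu\ll1$, all the modes of $h$ are in the mixing regime. Up to small errors, $\norm h_*$ controls every term in which $h$ enters $Q^+$ or $L$ (Lemma \ref{lem:weak}). Thus $\bar g$ almost solves the homogeneous equation, while $h$ is damped by the loss term $hL\bar g$, even if $h$ is large.

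The errors are small only on average in time, and one of them, $gLh$, grows linearly in $|v|$. We absorb it with an exponential weight whose exponent decreases whenever $Lh$ is not small and recovers afterwards. Decreasing weights go back to \cite{UA}.

\step{Hydrodynamic regime: $|k|\ll\nu$.}
Here a mode behaves almost like a homogeneous perturbation. Its momentum is nearly conserved while the thermal velocity decays, so it grows like $\e^\tau$ in the variables \eqref{def:g}. This is the shear instability of \cite{GZ,McN}. Proposition \ref{prop:mix} shows that the linearized flow is a compact perturbation of a contraction, in the spirit of \cite{Vidav}, and so the growth is due to eigenvalues. We then pass to the nonlinear equation as in \cite{GS}. We cannot exclude further instabilities of the homogeneous problem. However, for large $\nu$ they are also felt by the modes with $|k|=1$, which is enough to conclude.

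\subsection{Nonlinear problem}\label{sec:outNL}
Fix $\sfr,a_0,K$ as in Theorem \ref{thm:main}, and put $c_\sfr=(1-\sfr^2)/8$ and $R_0=2^{10}$. Choose $K_1\geq6/c_\sfr^2$ larger than the energy of all the data allowed in the theorem. Next, choose $0<a\leq\min\{1/3,a_0/2\}$ so small that
\begin{equation}\label{def:a}
2a\e^{2R_0}\sqrt{2K_1}\leq\frac14
\end{equation}
and $\norm{\bar F_{in}}_{1,a}\leq2$ for all these data. The latter is possible because $\e^{a|v|}\leq1+a|v|\e^{a_0|v|/2}$. Finally, let $K_2=\max\{K^2,2C_*\}$, where $C_*$ is the absolute constant in \eqref{bd:P2}. Let $\cS$ be the set of nonnegative $g=\bar g+h\in X_a$ satisfying \eqref{eq:normal} and
\[
\int|v|^2\bar g\dd v\leq K_1,\qquad\norm{\bar g}_{1,a}\leq2,\qquad\norm{\bar g}_{2,a}^2\leq K_2,\qquad\norm h_a\leq K .
\]
By construction $F_{in}\in\cS$. The main nonlinear estimate is the following.

\begin{proposition}\label{prop:boot}
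There exist $\nu_0,c_0>0$ such that, if $\nu\leq\nu_0$ and $g(0)\in\cS$, the solution of \eqref{eq:g} exists on $[0,1]$ and
\[
g(1)\in\cS,\qquad\norm{h(1)}_a\leq\e^{-c_0/2}\norm{h(0)}_a .
\]
Moreover, for $\tau\in[0,1]$,
\[
4c_0^2\leq\int|v|^2\bar g(\tau)\dd v\leq2K_1,\qquad\norm{\bar g(\tau)}_{1,a/2}\leq4,\qquad\norm{h(\tau)}_{a/2}\leq2\norm{h(0)}_a .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since \eqref{eq:g} is autonomous, we can apply Proposition \ref{prop:boot} on each interval $[n,n+1]$. We obtain a global solution, which is unique and nonnegative by Lemma \ref{lem:local}. Its energy and $\norm{\bar g}_{1,a/2}$ obey the bounds above for all $\tau$, and $\norm{h(\tau)}_{a/2}\leq C\e^{-c_0\tau/2}\norm{h(0)}_a$. By \eqref{def:g}, these estimates give (i) and (ii) with $a_1=a/2$ and $\kappa=c_0/2$. The three functions estimated in (iii), multiplied by their powers of $1+\nu t$, are the moments $\int(1,v,|v|^2)h\dd v$. Hence (iii) follows from $\cH\subset L^\infty(\TT^3)$.
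\end{proof}

\subsection{Notation}
We fix $c_\cH\geq1$ such that $|\phi\psi|_\cH\leq c_\cH|\phi|_\cH|\psi|_\cH$. Scalar functions of $v$ are viewed as $\cH$-valued functions that are constant in $x$. The maps $f\mapsto\bar f$ and $f\mapsto f-\bar f$ are orthogonal projections of $\cH$. We write $\jap\xi=(1+|\xi|^2)^{1/2}$ and
\begin{equation}\label{def:omega}
\omega[f]=c_\cH\sup_{v\in\RR^3}\frac{|Lf(v)|_\cH}{1+|v|}.
\end{equation}
Thus $|gLf|_\cH\leq\omega[f](1+|v|)|g|_\cH$, and $\omega[f]\leq C_\alpha\norm f_\alpha$ for every $\alpha>0$. Differential inequalities for norms are understood in integrated form.

\section{Preliminaries}\label{sec:prelim}

\subsection{Collision operator}
The estimates in this subsection are versions of known properties of the gain term: the gain of moments \cite{BGP}, the gain of integrability \cite{MM06,AG}, and compactness \cite{Lions,BD}. We prove them in the form needed here. For fixed $z=(v,w)$, the velocity $v'$ is uniformly distributed on a sphere:
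\[
v'=c+r\sigma,\qquad c=c(z)=\Big(1-\frac\beta2\Big)v+\frac\beta2w,\qquad r=r(z)=\frac\beta2|u| .
\]
We write $\cQ\Phi$ for the measure defined by \eqref{def:Q} with $f(v)g(w)$ replaced by $\Phi(v,w)$. We will use twice the elementary fact that, for $\sigma$ uniform on $\SS^2$, the variable $|c+r\sigma|$ has density
\begin{equation}\label{eq:arch}
\ell\mapsto\frac{\ell}{2|c|r}\qquad\text{on }\big[\,||c|-r|,\ |c|+r\,\big].
\end{equation}

\begin{lemma}\label{lem:gain}
For scalar $f,g$ and $\alpha>0$, with an absolute constant $C$,
\begin{align}
\norm{Q^+(f,g)}_{1,\alpha}&\leq\frac6\alpha\norm f_{1,\alpha}\norm g_{1,\alpha},\label{bd:L1}\\
\norm{Q^+(f,g)}_{2,\alpha}+\norm{Q^+(g,f)}_{2,\alpha}&\leq C\norm f_{1,\alpha}\norm g_{1,\alpha}^{2/3}\norm g_{2,\alpha}^{1/3}.\label{bd:L2}
\end{align}
Consequently, for $\cH$-valued $f,g$,
\begin{equation}\label{bd:gain}
\norm{Q^+(f,g)}_\alpha+\norm{Q^+(g,f)}_\alpha\leq C(1+\alpha^{-1})\norm f_{1,\alpha}\norm g_\alpha .
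\end{equation}
Moreover, $\cQ:L^2(B_R\times B_R)\to L^2(B_{2R})$ is compact for every $R>0$.
\end{lemma}

\begin{proof}
Let $M=|v|+|w|$. By \eqref{eq:cons} we have $|v'|\leq M$ for all $\sigma$, hence $|c|+r\leq M$. If $|c|\leq r/2$, then $|v'|\leq3r/2\leq3M/4$, so that $|u|\e^{\alpha|v'|}\leq M\e^{3\alpha M/4}\leq2\alpha^{-1}\e^{\alpha M}$. If $|c|>r/2$, the density \eqref{eq:arch} is at most $3/(2r)$, and $|u|\leq4r$. In both cases
\[
\frac{|u|}{4\pi}\int_{\SS^2}\e^{\alpha|v'|}\dd\sigma\leq\frac6\alpha\e^{\alpha|v|}\e^{\alpha|w|},
\]
which proves \eqref{bd:L1}.

For the $L^2$ bounds, let $\chi_\delta\geq0$ be a radial mollifier and set $\cQ_\delta\Phi=\chi_\delta*\cQ\Phi$. If $\sigma_1,\sigma_2$ are independent and uniform on $\SS^2$, the radial vector $r_1\sigma_1-r_2\sigma_2$ has density at most $(8\pi r_1r_2|y|)^{-1}$ on $\RR^3$, by \eqref{eq:arch}. By Newton's theorem, this bound persists after convolution with $\chi_\delta*\chi_\delta$. Since $|u_1||u_2|\leq16r_1r_2$, we obtain
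\begin{equation}\label{bd:TT}
\jap{\cQ_\delta\Phi,\cQ_\delta\Psi}_{L^2}=\iint\mathsf k_\delta(z_1,z_2)\Phi(z_1)\Psi(z_2)\dd z_1\dd z_2,\qquad0\leq\mathsf k_\delta\leq\frac1{|c(z_1)-c(z_2)|},
\end{equation}
for real $\Phi,\Psi$. Take $\Phi=\Psi=f\otimes g$ and apply the Hardy--Littlewood--Sobolev inequality in $(w_1,w_2)$, for fixed $(v_1,v_2)$. Letting $\delta\to0$, we find $\norm{Q^+(f,g)}_{L^2}\leq C\norm f_{L^1}\norm g_{L^{6/5}}$. The same holds for $Q^+(g,f)$, because both coefficients in $c(z)$ are at least $1/4$. Now \eqref{bd:L2} follows from $\e^{\alpha|v'|}\leq\e^{\alpha|v|}\e^{\alpha|w|}$ and H\"older's inequality. Estimate \eqref{bd:gain} follows from $|Q^+(f,g)|_\cH\leq c_\cH Q^+(|f|_\cH,|g|_\cH)$.

Finally, $|c(z_1)-c(z_2)|^{-1}$ is square integrable on $(B_R\times B_R)^2$. By \eqref{bd:TT}, the operators $\cQ_\delta^*\cQ_\delta$ are bounded in Hilbert--Schmidt norm, uniformly in $\delta$. Hence $\cQ$ is bounded, and the weak limit $\cQ^*\cQ$ is Hilbert--Schmidt. Therefore $\cQ$ is compact.
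\end{proof}

\begin{lemma}\label{lem:weak}
Let $\alpha$ range over a compact subset of $(0,\infty)$. For every $\eta>0$ there is $C_\eta$ such that, for $\cH$-valued $f,g$,
\begin{align}
\omega[f]&\leq\eta\norm f_\alpha+C_\eta\norm f_*,\label{bd:weakL}\\
\norm{Q^+(f,g)}_\alpha+\norm{Q^+(g,f)}_\alpha&\leq\eta\big(\norm{|v|f}_{1,\alpha}\norm g_\alpha+\norm f_\alpha\norm{|v|g}_{1,\alpha}\big)\notag\\
&\quad+\big(\eta\norm f_\alpha+C_\eta\norm f_*\big)\norm g_\alpha.\label{bd:weakQ}
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta_R\in C_c^\infty(\RR^3)$ take values in $[0,1]$ and equal $1$ on $B_R$. The functions $w\mapsto\zeta_R(w)|v-w|/(1+|v|)$ are bounded in $H^2(\RR^3)$, uniformly in $v$. Therefore
\[
\omega[f]\leq C_R\norm f_*+c_\cH\int_{|w|>R}(1+|w|)|f|_\cH\dd w,
\]
and \eqref{bd:weakL} follows by taking $R$ large.

For \eqref{bd:weakQ}, let $f_R$ and $g_R$ be the restrictions of $f$ and $g$ to $B_R$. By \eqref{bd:gain},
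\[
\norm{Q^+(f,g)-Q^+(f_R,g_R)}_\alpha\leq\frac CR\big(\norm{|v|f}_{1,\alpha}\norm g_\alpha+\norm f_\alpha\norm{|v|g}_{1,\alpha}\big).
\]
Fix $R$ with $C/R\leq\eta/2$. The function $Q^+(f_R,g_R)$ is supported in $B_{2R}$, where $\norm\cdot_\alpha\leq C_R\norm\cdot_{2,0}$. Being compact, $\cQ$ is within any $\eta'>0$, in operator norm, of a finite sum
\[
\Phi\mapsto\sum_j\jap{\Phi,\psi_j\otimes\psi_j'}e_j,\qquad\psi_j,\psi_j'\in C_c^\infty(B_R),\quad e_j\in L^2(B_{2R}).
\]
An operator between $L^2$ spaces has the same norm when it acts on Hilbert-valued functions. Also, $|f(v)g(w)|_\cH\leq c_\cH|f(v)|_\cH|g(w)|_\cH$. It follows that
\[
\norm{Q^+(f_R,g_R)}_{2,0}\leq c_\cH\eta'\norm f_{2,0}\norm g_{2,0}+c_\cH\sum_j\Big|\int f\psi_j\dd v\Big|_\cH\Big|\int g\psi_j'\dd v\Big|_\cH\norm{e_j}_{L^2}.
\]
The last sum is at most $C_{\eta'}\norm f_*\norm g_{2,0}$, and we choose $\eta'$ small in terms of $R$ and $\eta$. The proof for $Q^+(g,f)$ is the same.
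\end{proof}

We also record a lower bound on the collision frequency. If $p\geq0$ is scalar, satisfies \eqref{eq:normal}, and $\norm p_{L^2}^2\leq M$, then
\begin{equation}\label{bd:freq}
Lp(v)\geq\max\{|v|,c_M\},\qquad c_M>0 .
\end{equation}
The first bound is Jensen's inequality. For the second, choose $\ell$ with $M|B_\ell|=1/4$. Then $p$ has mass at most $1/2$ in any ball of radius $\ell$, and so $Lp\geq\ell/2$.

\subsection{Transport with damping}
Let $b(\tau,v)\in\cH$ satisfy $|b|_\cH\leq C(1+|v|)$ and $\jap{b\phi,\phi}_\cH\geq b_0|\phi|_\cH^2$ for all $\phi\in\cH$, where $b_0(\tau,v)$ is a scalar. Consider the equation
\[
\de_\tau f+\cT f+bf=s .
\]
For the unknown $\e^{3\tau}f(\tau,x+\nu^{-1}(\e^\tau-1)v,\e^\tau v)$, this is a linear ordinary differential equation in $\cH$ for each $v$. Translations in $x$ are isometries of $\cH$. Hence, for any $C^1$ function $\alpha(\tau)$, the scalar $y=\e^{\alpha(\tau)|v|}|f|_\cH$ satisfies, along the curves $\tau\mapsto\e^\tau v$,
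\begin{equation}\label{eq:y}
\de_\tau y+\nabla_v\cdot(vy)+Dy\leq\Sigma,\qquad D=b_0-(\alpha+\dot\alpha)|v|,\quad\Sigma=\e^{\alpha|v|}|s|_\cH .
\end{equation}
Suppose that $y\geq0$ satisfies an inequality of this form with $D$ bounded below. Integrating along the curves and then in $v$, we get
\begin{equation}\label{bd:y}
\frac{\rm d}{{\rm d}\tau}\int y+\int Dy\leq\int\Sigma,\qquad\frac{\rm d}{{\rm d}\tau}\int y^2+\int(3+2D)y^2\leq2\int\Sigma y .
\end{equation}
The local theory for \eqref{eq:g}, which is based on these bounds, is given in Appendix \ref{app}.

\section{Linear estimates}\label{sec:lin}

\subsection{The mixed inner product}

\begin{proof}[Proof of Proposition \ref{prop:mix}]
Let $\hat f_k(\xi)$ be the unitary Fourier transform of $f_k$ in $v$. It solves $\de_\tau\hat f_k-(\xi+k/\nu)\cdot\nabla_\xi\hat f_k=\hat s_k$, and \eqref{def:M} reads
\[
\cM_k=\nu\int m|\hat f_k|^2\dd\xi,\qquad m(\xi)=\frac{k\cdot\xi}{|k|^2\jap\xi}.
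\]
The symbol satisfies $|m|\leq|k|^{-1}$, $\xi\cdot\nabla m=\jap\xi^{-2}m$ and
\[
k\cdot\nabla m=\frac1{\jap\xi}-\frac{(k\cdot\xi)^2}{|k|^2\jap\xi^3}\geq\frac1{\jap\xi^3}.
\]
Integrating the transport equation for $|\hat f_k|^2$ against $m$ gives
\[
\frac{\rm d}{{\rm d}\tau}\cM_k+\int(k\cdot\nabla m)|\hat f_k|^2\dd\xi=-\nu\int(3m+\xi\cdot\nabla m)|\hat f_k|^2\dd\xi+2\nu\Re\int m\hat s_k\overline{\hat f_k}\dd\xi .
\]
Therefore
\[
\frac{\rm d}{{\rm d}\tau}\cM_k+\norm{f_k}_{H^{-3/2}}^2\leq\frac\nu{|k|}\big(5\norm{f_k}_{L^2}^2+\norm{s_k}_{L^2}^2\big),\qquad|\cM_k|\leq\frac\nu{|k|}\norm{f_k}_{L^2}^2 .
\]
We integrate over $[0,T]$, multiply by $(1+|k|^2)^2$, and sum over $|k|\geq k_0$.
\end{proof}

\subsection{Linearization at a cooling profile}\label{sec:linG}
Let $G\leq A\e^{-b|v|}$ be a cooling profile. In this subsection and in Section \ref{sec:inst}, we set $a=\min\{b,1\}/2$, and constants may depend on $G$. The linearization of \eqref{eq:g} at $G$, with a source $s$, is
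\begin{equation}\label{eq:lin}
\de_\tau f+\cT f+fLG=\cK f+s,\qquad\cK f=Q^+(G,f)+Q^+(f,G)-GLf .
\end{equation}
By \eqref{bd:gain}, $\cK$ is bounded on $X_a$. By \eqref{bd:freq}, $LG-a|v|\geq c_1(1+|v|)$ for some $c_1>0$. Hence $\cT+LG$ generates a strongly continuous semigroup $U(\tau)$ on $X_a$, with $\norm{U(\tau)}\leq\e^{-c_1\tau}$. Define
\[
\norm f_\cD=\int_0^1\norm{(1+|v|)f}_{1,a}\dd\tau+\Big(\int_0^1\norm{(1+|v|)^{1/2}f}_{2,a}^2\dd\tau\Big)^{1/2},\qquad\norm f_Y=\sup_{[0,1]}\norm f_a+\norm f_\cD,
\]
and let $Y$ be the space of $f\in C([0,1];X_a)$ with $\norm f_Y<\infty$.

\begin{lemma}\label{lem:Y}
Suppose that $f_0\in X_a$ and $|s|_\cH\leq s_1+(1+|v|)s_2$, with $s_1,s_2\geq0$. If the right-hand side below is finite, \eqref{eq:lin} has a unique solution $f\in Y$ with $f(0)=f_0$, and
\[
\norm f_Y\leq C\Big(\norm{f_0}_a+\int_0^1\norm{s_1}_a\dd\tau+\norm{s_2}_\cD\Big).
\]
The constant $C$ does not depend on $\nu$.
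\end{lemma}

\begin{proof}
Suppose first that $\cK$ is absent. The bound then follows from \eqref{bd:y} with $D\geq c_1(1+|v|)$. In the $L^2$ inequality, we absorb $2(1+|v|)\e^{a|v|}s_2y$ by Young's inequality. Applying the bound to $s\mathbf 1_{|v|>R}$ shows that $f$ is a uniform limit of solutions with sources in $L^1(0,1;X_a)$, so it is continuous in time. The bounded operator $\cK$ is included by Picard iteration and Gr\"onwall's lemma.
\end{proof}

Let $S$ be the time-one map of \eqref{eq:lin} with $s=0$. Spectral statements refer to the complexification of $X_a$. The operator $S$ commutes with translations in $x$. We denote by $S_0$ its restriction to functions independent of $x$, and by $S_{\neq}$ its restriction to functions with $\bar f=0$. Their spectral radii are $\lambda_0$ and $\lambda$ respectively. Note that $S_0$ does not depend on $\nu$.

\begin{proposition}\label{prop:spec}
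The operator $S-U(1)$ is compact. In particular, the spectrum of $S$ in $\{|z|\geq1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, $\lambda_0\geq\e$, and there exists $\nu_1$ such that $\lambda^2>\lambda_0$ for all $\nu\geq\nu_1$.
\end{proposition}

\begin{proof}
\step{Compactness.}
Let $f$ solve \eqref{eq:lin} with $s=0$ and $f(0)=f_0$. Duhamel's formula and Lemmas \ref{lem:weak} and \ref{lem:Y} give
\begin{equation}\label{bd:SU}
\norm{(S-U(1))f_0}_a\leq\int_0^1\norm{\cK f}_a\dd\tau\leq C\eta\norm{f_0}_a+C_\eta\Big(\int_0^1\norm f_*^2\dd\tau\Big)^{1/2}.
\end{equation}
We claim that the map $f_0\mapsto f$ is compact from $X_a$ to $L^2(0,1;H^{-3/2}(\RR^3;\cH))$. Since $\norm{\cK f-fLG}_{2,0}\leq C\norm{f_0}_a$, Proposition \ref{prop:mix} bounds the modes with $|k|\geq k_0$ by $C(\nu/k_0)^{1/2}\norm{f_0}_a$. For each of the finitely many other modes, $f_k$ is bounded in $L^2(\e^{2a|v|}{\rm d}v)$, which embeds compactly in $H^{-3/2}(\RR^3)$. In addition, $\de_\tau f_k$ is bounded in $H^{-1}(\RR^3)$. The claim follows from the Arzel\`a--Ascoli theorem.

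As $\eta$ is arbitrary in \eqref{bd:SU}, $S-U(1)$ is compact. Since $\norm{U(1)}<1$, the statement about the spectrum follows from the analytic Fredholm theorem.

\step{Growing modes.}
If $f$ is independent of $x$, conservation of momentum in collisions gives $\frac{\rm d}{{\rm d}\tau}\int v_1f\dd v=\int v_1f\dd v$. Thus $\e$ is an eigenvalue of the adjoint of $S_0$, and $\lambda_0\geq\e$. In particular, $S_0$ has an isolated eigenvalue $z_0$ with $|z_0|=\lambda_0$.

Let $S_1$ be the action of $S$ on the mode $k=(1,0,0)$, viewed as an operator on functions of $v$. The equation for this mode is the one for $k=0$ with the source $-i\nu^{-1}v_1f_k$. By Lemma \ref{lem:Y} with $s_2=\nu^{-1}|f_k|$, we have $\norm{S_1-S_0}\leq C/\nu$. Take a small closed disc centered at $z_0$ which lies in $\{|z|^2>\lambda_0\}$ and contains no other point of the spectrum of $S_0$. The Riesz projection associated with its boundary is continuous in the operator norm. For large $\nu$, the projection for $S_1$ is therefore nonzero. So $S_1$, and hence $S_{\neq}$, has spectrum in the disc.
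\end{proof}

\section{Nonlinear estimates}\label{sec:NL}

\subsection{The mixing regime}
We return to the constants fixed in Section \ref{sec:outNL}.

\begin{proof}[Proof of Proposition \ref{prop:boot}]
Let $N=\norm{h(0)}_a\leq K$ and $\theta(\tau)=\omega[h(\tau)]/N$. If $N=0$, then $h\equiv0$ by uniqueness and translation invariance, and we set $\theta=0$. For a constant $\Lambda\geq4K+1$ to be chosen, define
\begin{gather*}
\alpha(\tau)=a+\frac{a\tau}4-\Lambda\int_0^\tau\theta\dd\tau',\qquad W=\e^{\alpha(\tau)|v|},\\
P=W\bar g,\qquad H=W|h|_\cH,\qquad y=P+H,\qquad E=\int|v|^2\bar g\dd v .
\end{gather*}
The bootstrap hypotheses on an interval $[0,T]\subset[0,1]$ are
\begin{equation}\label{bd:boot}
\Lambda\int_0^T\theta\dd\tau\leq\frac a4,\qquad E\leq2K_1,\qquad\norm P_{L^1}\leq4,\qquad\norm P_{L^2}^2\leq2K_2,\qquad\norm H_0\leq2N .
\end{equation}
They imply $3a/4\leq\alpha\leq5a/4$ and
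\begin{equation}\label{bd:alpha}
\alpha+\dot\alpha\leq\frac12-\Lambda\theta\leq1-\omega[h].
\end{equation}
By Lemmas \ref{lem:local} and \ref{lem:persist}, the quantities in \eqref{bd:boot} are continuous in time, and the solution extends as long as they are bounded. In particular, \eqref{bd:boot} holds for small $T$, and it suffices to improve it.

Below, $C$ depends on $\sfr,a,K,K_1,K_2$, but not on $\Lambda,\eta,\nu,N$ or $T$. The constant $C_\eta$ may also depend on $\eta$. From \eqref{bd:boot} and \eqref{bd:freq} we get
\[
\theta\leq C,\qquad L\bar g\geq\max\{|v|,2c_0\},
\]
where $c_0>0$ depends only on $K_2$.

\step{The weighted system.}
Let $q=Q^+(g,g)-Q^+(\bar g,\bar g)=Q^+(h,g)+Q^+(\bar g,h)$. Projecting \eqref{eq:g}, we find
\begin{align}
\de_\tau\bar g+\nabla_v\cdot(v\bar g)+\bar gL\bar g&=Q^+(\bar g,\bar g)+\bar q-\overline{hLh},\label{eq:gbar}\\
\de_\tau h+\cT h+hL\bar g&=q-\bar q-\bar gLh-\big(hLh-\overline{hLh}\big).\label{eq:h}
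\end{align}
Set $\cR=W|q|_\cH+N\theta y$ and $D=L\bar g-(\alpha+\dot\alpha)|v|$. By \eqref{def:omega} and \eqref{eq:y},
\begin{align}
\de_\tau P+\nabla_v\cdot(vP)+DP&\leq WQ^+(\bar g,\bar g)+\cR+N\theta|v|y,\label{eq:P}\\
\de_\tau H+\nabla_v\cdot(vH)+DH&\leq\cR+N\theta|v|y.\label{eq:H}
\end{align}
By \eqref{bd:alpha} and \eqref{bd:gain},
\begin{equation}\label{bd:D}
D\geq\frac12L\bar g+\Lambda\theta|v|,\qquad\norm{WQ^+(\bar g,\bar g)}_0\leq C,\qquad\norm\cR_0\leq CN .
\end{equation}

\step{Bounds on the dissipation.}
Since $\Lambda\geq4N$, we have $D-2N\theta|v|\geq\frac12(1+\Lambda\theta)|v|$. Adding \eqref{eq:P} and \eqref{eq:H}, and using \eqref{bd:y}, we obtain
\begin{equation}\label{bd:diss}
\int_0^T\!\!\int(1+\Lambda\theta)|v|(y+y^2)\dd v\dd\tau\leq C .
\end{equation}
Integrating \eqref{eq:H} and using \eqref{bd:D} and \eqref{bd:diss}, we also get
\begin{equation}\label{bd:dissH}
\int_0^T\!\!\int|v|H\dd v\dd\tau\leq CN .
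\end{equation}

\step{Bounds on the errors.}
By \eqref{eq:h} and \eqref{bd:boot}, $\norm{\de_\tau h+\cT h}_{2,0}\leq CN$. Here the exponential weight absorbs the factor $1+|v|$ in the loss terms. Proposition \ref{prop:mix} with $k_0=1$ yields
\[
\int_0^T\norm h_*\dd\tau\leq C\sqrt\nu\,N .
\]
We insert this bound in Lemma \ref{lem:weak}, applied to the pairs $(h,g)$ and $(h,\bar g)$. The terms with the extra factor $|v|$ are controlled by \eqref{bd:diss} and \eqref{bd:dissH}. The result is
\begin{equation}\label{bd:small}
\int_0^T\theta\dd\tau\leq C(\eta+C_\eta\sqrt\nu),\qquad\int_0^T\norm\cR_0\dd\tau\leq C(\eta+C_\eta\sqrt\nu)N .
\end{equation}
We set $\delta=\Lambda^{-1}+\eta+C_\eta\sqrt\nu$, and we will choose the parameters so that $\delta\leq1$. From \eqref{bd:diss},
\begin{equation}\label{bd:small2}
\int_0^T\theta\int|v|(y+y^2)\dd v\dd\tau\leq C\delta .
\end{equation}

\step{The spatial average.}
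In this step, $\mathsf f$ denotes various nonnegative functions of $\tau$ with $\int_0^T\mathsf f\dd\tau\leq C\delta$. By \eqref{eq:cons} and Jensen's inequality,
\[
\int|v|^2Q(\bar g,\bar g)\dd v=-c_\sfr\iint|v-w|^3\bar g(v)\bar g(w)\dd v\dd w\leq-c_\sfr E^{3/2}.
\]
The last two terms of \eqref{eq:gbar} contribute at most $C\norm\cR_{L^1}$ to $\dot E$. Since $3E-c_\sfr E^{3/2}\leq4/c_\sfr^2$, we find
\begin{equation}\label{bd:E}
\dot E\leq2E-c_\sfr E^{3/2}+\mathsf f\leq-\Big(E-\frac34K_1\Big)+\mathsf f .
\end{equation}

Next, $W\leq1+2a\e^{2R_0}|v|$ for $|v|\leq R_0/a$. By \eqref{def:a} and $\int|v|\bar g\leq\sqrt{2K_1}$, the integral of $P$ over this ball is at most $5/4$. Hence
\[
\int DP\dd v\geq\frac12\int|v|P\dd v\geq\frac{R_0}{2a}\Big(\norm P_{L^1}-\frac54\Big).
\]
On the other hand, \eqref{bd:L1} gives $\norm{WQ^+(\bar g,\bar g)}_{L^1}\leq96/\alpha\leq128/a=R_0/(8a)$. Using \eqref{bd:small} and \eqref{bd:small2} in \eqref{eq:P}, we arrive at
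\begin{equation}\label{bd:P1}
\frac{\rm d}{{\rm d}\tau}\norm P_{L^1}\leq-\frac{R_0}{2a}\Big(\norm P_{L^1}-\frac32\Big)+\mathsf f .
\end{equation}

Finally, \eqref{bd:L2} gives $\norm{WQ^+(\bar g,\bar g)}_{L^2}\leq C'\norm P_{L^2}^{1/3}$ with an absolute constant $C'$. By \eqref{bd:y} and Young's inequality, there is an absolute constant $C_*$ such that
\begin{equation}\label{bd:P2}
\frac{\rm d}{{\rm d}\tau}\norm P_{L^2}^2\leq-3\norm P_{L^2}^2+2C'\norm P_{L^2}^{4/3}+\mathsf f\leq-\big(\norm P_{L^2}^2-C_*\big)+\mathsf f .
\end{equation}

Let $(Z,\widetilde K)$ be any of the pairs $(E,K_1)$, $(\norm P_{L^1},2)$, $(\norm P_{L^2}^2,K_2)$. Then $Z(0)\leq\widetilde K$, and \eqref{bd:E}--\eqref{bd:P2} imply
\begin{equation}\label{bd:Z}
Z(\tau)\leq\Big(\frac34+\frac14\e^{-\tau}\Big)\widetilde K+C\delta .
\end{equation}

\step{The non-zero modes.}
We have $D\geq c_0+\Lambda\theta|v|$. From \eqref{eq:H}, \eqref{bd:small} and \eqref{bd:small2},
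\[
\norm{H(\tau)}_{L^1}\leq\e^{-c_0\tau}\norm{H(0)}_{L^1}+C\delta N .
\]
In the $L^2$ estimate we use $2N\theta|v|yH\leq2\Lambda\theta|v|H^2+N^2\theta|v|y^2$, which gives
\[
\frac{\rm d}{{\rm d}\tau}\norm H_{L^2}^2+2c_0\norm H_{L^2}^2\leq4N\norm\cR_{L^2}+N^2\theta\int|v|y^2\dd v .
\]
The time integral of the right-hand side is at most $C\delta N^2$. Since $\norm{H(0)}_0=N$, we conclude that
\begin{equation}\label{bd:Hfinal}
\norm{H(\tau)}_0\leq\big(\e^{-c_0\tau}+C\sqrt\delta\big)N .
\end{equation}

\step{Choice of the parameters.}
We first take $\Lambda$ large, then $\eta$ small, and then $\nu_0$ small. In this way we can arrange that, for all $\nu\leq\nu_0$:
\begin{itemize}
\item $\Lambda\int_0^T\theta\dd\tau\leq a/8$, by \eqref{bd:small};
\item $C\delta\leq\widetilde K/10$ in \eqref{bd:Z};
\item $C\sqrt\delta\leq\e^{-c_0/2}-\e^{-c_0}$ in \eqref{bd:Hfinal}.
\end{itemize}
Then all the bounds in \eqref{bd:boot} are improved, so they hold with $T=1$. At $\tau=1$ we have $\alpha(1)\geq a$, $Z(1)\leq\widetilde K$ and $\norm{H(1)}_0\leq\e^{-c_0/2}N$. Hence $g(1)\in\cS$ and $\norm{h(1)}_a\leq\e^{-c_0/2}N$. The remaining upper bounds in the proposition are contained in \eqref{bd:boot}. The lower bound follows from $\sqrt E\geq L\bar g(0)\geq2c_0$, where $L\bar g$ is evaluated at $v=0$.
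\end{proof}

\subsection{The hydrodynamic regime}\label{sec:inst}
We use the notation of Section \ref{sec:linG}.

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Fix $\nu\geq\nu_1$. Constants may now depend on $\nu$.

\step{The nonlinear time-one map.}
The perturbation $f=g-G$ solves \eqref{eq:lin} with $s=Q(f,f)$. We have
\[
|Q(f,f')|_\cH\leq|Q^+(f,f')|_\cH+C\norm{f'}_a(1+|v|)|f|_\cH .
\]
By \eqref{bd:gain} and Lemma \ref{lem:Y}, the solution of \eqref{eq:lin} with zero datum and source $Q(f,f')$ is a bounded bilinear function of $(f,f')\in Y\times Y$ with values in $Y$. The contraction principle provides $\delta_*>0$ such that, if $\norm{f(0)}_a\leq\delta_*$, the solution exists on $[0,1]$ and
\begin{equation}\label{bd:map}
\norm{f(1)-Sf(0)}_a\leq C\norm{f(0)}_a^2 .
\end{equation}

\step{Choice of the perturbation.}
By Proposition \ref{prop:spec}, $\lambda>1$ and the spectrum of $S_{\neq}$ on the circle $|z|=\lambda$ consists of finitely many eigenvalues. Let $m+1$ be the size of their largest Jordan block, and put $A_n=(1+n)^m\lambda^n$. Then $\norm{S_{\neq}^n}\leq CA_n$. Hence the real functions $\varphi\in X_a$ with $\bar\varphi=0$ and $\norm{S^n\varphi}_a=o(A_n)$ form a closed subspace. It does not contain every real function with zero average: it misses the real or the imaginary part of the last vector in a longest Jordan chain. By density, we can choose $\varphi\in C_c^\infty(\TT^3\times\RR^3)$ with $\bar\varphi=0$ outside this subspace.

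Up to an error $o(\lambda^n)$ in $X_a$, the functions $S^n\varphi$ lie in a fixed finite-dimensional space. On that space, $\norm\cdot_a$ is equivalent to the norm of $L^1_{x,v}$. Therefore there are $c_\varphi,C_\varphi>0$ and an infinite set $I\subset\mathbb N$ such that
\begin{equation}\label{bd:phi}
\norm{S^n\varphi}_a\leq C_\varphi A_n\quad(n\geq0),\qquad\norm{S^n\varphi}_{L^1_{x,v}}\geq c_\varphi A_n\quad(n\in I).
\end{equation}
The spectral radius of $S$ is $\max\{\lambda_0,\lambda\}<\lambda^2$. So we can also fix $\lambda_1<\lambda^2$ with $\norm{S^n}\leq C\lambda_1^n$ for all $n$.

\step{Iteration.}
Let $f(0)=\eps\varphi$. We claim that there is $C_1$ such that, for all small $\delta>0$ and all $n$ with $\eps A_n\leq\delta$, the solution exists on $[0,n]$ and
\begin{equation}\label{bd:iter}
\norm{f(n)-\eps S^n\varphi}_a\leq C_1(\eps A_n)^2 .
\end{equation}
Suppose that this holds for all $j<n$. If $C_1\delta\leq C_\varphi$ and $2C_\varphi\delta\leq\delta_*$, then $\norm{f(j)}_a\leq2C_\varphi\eps A_j\leq\delta_*$, so \eqref{bd:map} applies on each $[j,j+1]$. Since $A_j\leq\lambda^{j-n}A_n$,
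\[
\norm{f(n)-\eps S^n\varphi}_a\leq C\sum_{j<n}\lambda_1^{n-1-j}(2C_\varphi\eps A_j)^2\leq CC_\varphi^2(\eps A_n)^2\sum_{i\geq1}\Big(\frac{\lambda_1}{\lambda^2}\Big)^i .
\]
This determines $C_1$, independently of $\delta$, and proves the claim by induction.

For $n\in I$, take $\eps_n=\delta/A_n$. Then $\eps_n\to0$. Since $G$ is positive and continuous, $G+\eps_n\varphi\geq0$ for large $n$, and we discard the other indices. Since $S^n\varphi$ has zero average in $x$, \eqref{bd:phi} and \eqref{bd:iter} give
\[
\norm{g(n)-\bar g(n)}_{L^1_{x,v}}\geq c_\varphi\delta-C_1\delta^2\geq\frac12c_\varphi\delta=:\delta_0,
\]
once $\delta$ is fixed small enough. The change of variables \eqref{def:g} preserves the $L^1_{x,v}$ norm, so the theorem holds with $t_n=(\e^n-1)/\nu$.
\end{proof}

\appendix
\section{Local theory}\label{app}

\begin{lemma}\label{lem:local}
Let $0<\alpha_0\leq1$ and let $g_{in}\geq0$ satisfy $\norm{g_{in}}_{\alpha_0}\leq M$. There is $T>0$, depending only on $\alpha_0$ and $M$, such that \eqref{eq:g} has a nonnegative solution in $C([0,T];X_{\alpha_0/2})$ with datum $g_{in}$. Solutions of \eqref{eq:g}, of any sign, are determined by their data, and they preserve \eqref{eq:normal}.
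\end{lemma}

\begin{proof}
Let $g^0=0$ and define
\[
\de_\tau g^{n+1}+\cT g^{n+1}+g^{n+1}Lg^n=Q^+(g^n,g^n),\qquad g^{n+1}(0)=g_{in}.
\]
All iterates are nonnegative. Choose $\gamma$ such that $1+\omega[f]\leq\gamma$ whenever $\norm f_{\alpha_0/2}\leq2M$. Let $\alpha(\tau)=\alpha_0-\gamma\tau$, with $\gamma T\leq\alpha_0/4$. If $\norm{g^n(\tau)}_{\alpha(\tau)}\leq2M$ on $[0,T]$, then \eqref{eq:y} holds for $g^{n+1}$ with $D\geq-\gamma$. By \eqref{bd:y} and \eqref{bd:gain},
\[
\norm{g^{n+1}(\tau)}_{\alpha(\tau)}\leq\e^{\gamma\tau}(M+CM^2\tau)\leq2M
\]
for small $T$.

We estimate $g^{n+1}-g^n$ with the smaller exponent $\alpha'(\tau)=\alpha(\tau)-\alpha_0/4$. The source in its equation is
\[
Q^+(g^n,g^n)-Q^+(g^{n-1},g^{n-1})-g^nL(g^n-g^{n-1}).
\]
Its norm in $X_{\alpha'}$ is at most $CM\norm{g^n-g^{n-1}}_{\alpha'}$, because the difference between the two exponents absorbs the factor $1+|v|$. Hence the iterates converge in $C([0,T];X_{\alpha_0/2})$ if $T$ is small. The same estimate, applied on successive short intervals to the difference of two solutions, gives uniqueness. Finally, \eqref{eq:cons} gives $\frac{\rm d}{{\rm d}\tau}\int\bar g=0$ and $\frac{\rm d}{{\rm d}\tau}\int v\bar g=\int v\bar g$.
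\end{proof}

\begin{lemma}\label{lem:persist}
Let $g=\bar g+h\geq0$ be a solution on $[0,T]$ satisfying \eqref{eq:normal}. Let $\alpha\in C^1([0,T];(0,1])$ satisfy $\alpha+\dot\alpha\leq1-\omega[h]$, and assume that $g(0)\in X_{\alpha(0)}$. Then $\tau\mapsto\e^{\alpha(\tau)|v|}g(\tau)$ is continuous with values in $X_0$, either on $[0,T]$, or on an interval $[0,T')\subset[0,T]$ on which its norm is unbounded.
\end{lemma}

\begin{proof}
We freeze the coefficient $Lg$ and consider
\begin{equation}\label{eq:frozen}
\de_\tau f+\cT f+fLg=Q^+(f,f),\qquad f(0)=g(0).
\end{equation}
Since $L\bar g\geq|v|$, we may take $b_0=|v|-\omega[h](1+|v|)$ in \eqref{eq:y}, and then $D\geq-\omega[h]$. By \eqref{bd:y}, the propagator of the left-hand side of \eqref{eq:frozen} is bounded from $X_{\alpha(\tau')}$ to $X_{\alpha(\tau)}$, uniformly in $\tau'\leq\tau$. After conjugation by the weight it is strongly continuous on $X_0$, as one checks on data with compact support in $v$.

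By \eqref{bd:gain}, $Q^+$ is a bounded bilinear map on $X_{\alpha(\tau)}$. Picard iteration thus gives a solution of \eqref{eq:frozen} with $\e^{\alpha(\tau)|v|}f$ continuous in $X_0$, and it can be continued as long as its norm stays bounded. The function $g$ also solves \eqref{eq:frozen}. Estimating $f-g$ with a small decreasing exponent, as in the proof of Lemma \ref{lem:local}, shows that $f=g$.
\end{proof}

\end{document}
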